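\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,titlesec,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fqm}{\mathbb{F}_{q^m}}
\newcommand{\kk}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
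\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\SSup}{\operatorname{SS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}
\title{Ramanujan bounds for spherical functions over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that two unit vectors in an irreducible representation $\pi$ of a finite reductive group $G(\Fq)$, fixed by two spherical subgroups, have inner product $O((q^{\delta}/\dim\pi)^{1/2})$. Here $\delta$ is the dimension of the cone of nilpotent covectors annihilating both Lie algebras. We deduce square-root cancellation, at all regular points, for the spherical functions of every symmetric space over a finite field of odd characteristic. Up to a constant factor, this extends the Ramanujan bound for finite upper half planes to arbitrary rank.
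\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a finite field $\Fq$ of odd characteristic, and let $K\subset G$ be the fixed subgroup of an involution. An element $g\in G(\Fq)$ defines an invariant directed graph on the finite symmetric space $X=G(\Fq)/K(\Fq)$, of some valency $n_g$. Every eigenvalue $\lambda$ of this graph belongs to an irreducible representation $\pi$ of $G(\Fq)$. When $\pi$ occurs once in $\mathbb{C}[X]$, the ratio $\lambda/n_g$ is the value at $g$ of the spherical function of $\pi$. This paper is about the size of these numbers.

If $G=GL_2$ and $K$ is a non-split torus, $X$ is the finite upper half plane. Terras and her collaborators conjectured that its graphs are Ramanujan. This was proved using Weil's estimates for the principal series and a theorem of Katz \cite{Kat93} for the cuspidal representations. See \cite{Ter99} for an account, and \cite{BST04} for further examples of rank one. These results raise the problem of finding and proving the corresponding estimate in higher rank.

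The literal bound $\lambda=O(\sqrt{n_g})$ fails in higher rank, because $\mathbb{C}[X]$ can contain small representations. So the estimate has to involve $\dim\pi$. For a space of rank $r$ and a regular element $g$, the Plancherel formula gives $\lambda=O(q^{r/2}n_g/\sqrt{\dim\pi})$, which is already trivial for the upper half plane. We remove the factor $q^{r/2}$: for all regular $g$ and all $\pi$,
\begin{equation}\label{eq:intro}
|\lambda|\leq C\,\frac{n_g}{\sqrt{\dim\pi}},
\end{equation}
where $C$ depends only on the type of the symmetric space. It follows that all eigenvalues, apart from a proportion $O(1/q)$, are $O(\sqrt{n_g})$. The underlying estimate for spherical functions has the optimal order of magnitude (Corollary \ref{cor:graphs}). We do not determine the best constant, and in particular we do not recover the constant $2$ for the upper half plane.

We obtain \eqref{eq:intro} from a statement about two arbitrary spherical subgroups, in arbitrary relative position and in any characteristic (Theorem \ref{thm:main}).

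Spherical functions of higher rank have been computed in special cases, notably for $GL_{2n}/Sp_{2n}$ in \cite{BKS90} and for $G(\mathbb{F}_{q^2})/G(\Fq)$ in \cite{Hen01}. Their study by means of sheaves goes back to Ginzburg \cite{Gin89} and Grojnowski \cite{Gro92}. Multiplicities in $\mathbb{C}[X]$ were studied by Lusztig \cite{Lus90b}, and were bounded for spherical spaces in \cite{AA19}, \cite{She19}. To our knowledge, \eqref{eq:intro} was available only in cases where there are explicit formulas.

Our proof uses no formula for an individual spherical function. We realize the projector onto a whole Lusztig series, acting on functions on double cosets, as the trace function of a complex. Schur orthogonality bounds the weights of this complex, and its singular support bounds the degrees of its stalks. Reading weights from mean squares is a standard method, see \cite{Kat05}. The idea of bounding the values of an eigenfunction through the characteristic variety is taken from Sawin's work on the sup-norm problem \cite{Saw21}. Nilpotency of the singular support is proved as for character sheaves \cite{MV88}, \cite{Gin89}.

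\subsection{Organization of the paper.}
Section \ref{sec:statement} fixes the notation and states the main theorem.

Section \ref{sec:trace} shows how a mean square estimate for a trace function, together with a bound on the singular support, gives a pointwise estimate.

Section \ref{sec:proof} contains the proof of the main theorem.

Section \ref{sec:symmetric} treats symmetric spaces and their graphs.

\section{Correlation of spherical vectors}\label{sec:statement}

\subsection{Notations.}
Let $p$ be the characteristic of $\Fq$. It is arbitrary until Section \ref{sec:symmetric}. Choose a prime $\ell\neq p$ and identify $\Ql$ with $\mathbb{C}$. Varieties over $\Fq$ are viewed as varieties over $\kk$ with a Frobenius map $F$. For a mixed complex $\cF$ of $\Ql$-sheaves on such a variety $S$, we write $t_{\cF,m}$ for its trace function on $S(\Fqm)$. All algebraic groups are taken with their reduced structure.

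Let $G$ be a connected reductive group over $\Fq$. Choose an $F$-stable Borel subgroup $B=TU$, with $T$ an $F$-stable maximal torus. Let $W$ be the Weyl group, and fix a representative $\dot w$ of each $w\in W$. Put $\cB=G/B$ and $Y=G/U$. For $x\in\cB$, let $\fb_x\subset\fg$ be the Lie algebra of the stabilizer of $x$. The nilpotent cone is the closed subset
\[
\cN=\bigcup_{x\in\cB}\fb_x^{\perp}\subset\fg^*.
\]
A closed subgroup of $G$ is \emph{spherical} if it has finitely many orbits on $\cB$. Representations of finite groups are complex and unitary.

\subsection{Lusztig series.}\label{sec:series}
A \emph{Kummer sheaf} on a torus over $\kk$ is a rank one summand of the direct image of $\Ql$ under $t\mapsto t^n$, for some $n$ prime to $p$. For $m\geq1$ and $w\in W$, the characters $\theta$ of the finite group
\[
T_{w,m}=\{t\in T:\dot wF^m(t)\dot w^{-1}=t\}
\]
are the trace functions of the Kummer sheaves $\cL_\theta$ on $T$ fixed by $wF^m$. Let $R_{w,m}^\theta$ be the corresponding Deligne--Lusztig virtual character of $G(\Fqm)$. Its degree does not depend on $\theta$.

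For an $F^m$-stable $W$-orbit $\fo$ of Kummer sheaves on $T$, let $\Irr_m(\fo)$ be the set of irreducible representations of $G(\Fqm)$ occurring in some $R^\theta_{w,m}$ with $\cL_\theta\in\fo$. These sets are the geometric Lusztig series. They partition the irreducible representations, and the regular character equals $|W|^{-1}\sum_{w,\theta}R_{w,m}^\theta(1)R_{w,m}^\theta$; see \cite[\S\S5--7]{DL76} or \cite[Chapters 12, 13]{DM91}. Projecting to one series gives
\begin{equation}\label{eq:series}
\sum_{\pi\in\Irr_m(\fo)}\dim\pi\cdot\tr\pi=\frac1{|W|}\sum_{w\in W}R^1_{w,m}(1)\sum_{\theta:\ \cL_\theta\in\fo}R^\theta_{w,m}.
\end{equation}

\subsection{The main result.}
Let $H_1,H_2\subset G$ be spherical subgroups defined over $\Fq$, with Lie algebras $\fh_1,\fh_2$. Put
\[
\Lambda=\cN\cap\fh_1^\perp\cap\fh_2^\perp,\qquad \delta=\dim\Lambda.
\]
In a representation of $G(\Fqm)$, let $e_i$ be the orthogonal projector onto the vectors fixed by $H_i(\Fqm)$.

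\begin{definition}
The triple $(G,H_1,H_2)$ has complexity at most $c$ if, over $\kk$, there is a closed embedding of groups $G\subset GL_n$ with $n\leq c$, such that each of $G,H_1,H_2$ is the zero set in $GL_n$ of polynomials of degree at most $c$ in the matrix entries.
\end{definition}

Replacing $H_2$ by a conjugate does not affect this condition.

\begin{theorem}\label{thm:main}
For every $c$ there is a constant $C$, independent of $q$, with the following property. If $(G,H_1,H_2)$ has complexity at most $c$, then for every $F$-stable orbit $\fo$
\[
\sum_{\pi\in\Irr_1(\fo)}\dim\pi\cdot\tr(e_1e_2\mid\pi)\leq Cq^{\delta}.
\]
\end{theorem}

If $(u_a)$ and $(v_b)$ are orthonormal bases of $e_1\pi$ and $e_2\pi$, then $\tr(e_1e_2\mid\pi)=\sum_{a,b}|\langle v_b,u_a\rangle|^2$. So all terms of the sum are nonnegative, and we get

\begin{corollary}\label{cor:vectors}
Let $\pi$ be an irreducible representation of $G(\Fq)$. Let $u,v\in\pi$ be unit vectors fixed by $H_1(\Fq)$ and $H_2(\Fq)$, respectively. Then
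\[
|\langle u,v\rangle|^2\leq \frac{Cq^\delta}{\dim\pi}.
\]
\end{corollary}

\begin{remark}
For $\delta=0$ the vectors $u,v$ are, up to a constant, no more correlated than two random unit vectors. The factor $q^\delta$ is needed in general. For $H_1=H_2=B$ and the trivial orbit $\fo$, the sum in the theorem is $|\cB(\Fq)|$, and $\delta=\dim\cB$.
\end{remark}

\begin{remark}
The corollary also covers eigenvectors. Let $\psi_i:H_i\to S_i$ be homomorphisms to tori, and suppose that $u,v$ transform by $\chi_1\circ\psi_1$ and $\chi_2\circ\psi_2$. Apply the corollary to the graphs of the $\psi_i$ in $G\times S_1\times S_2$ and to $\pi\boxtimes\chi_1^{-1}\boxtimes\chi_2^{-1}$. The number $\delta$ is unchanged, and the constant is independent of the $\chi_i$. For two tori in $SL_2$ and the Weil representation, estimates of this kind, with explicit constants, appear in \cite{GHS08}.
\end{remark}

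\section{Pointwise bounds for trace functions}\label{sec:trace}

\subsection{Singular support.}
A constructible complex $\cF$ on a smooth variety $S$ has a singular support $\SSup(\cF)$, a closed conical subset of $T^*S$. We write $\SSup(\cF)_s$ for its fiber at $s$. We use the following properties, see \cite{Bei16}, and \cite{Bar23} for $\Ql$-coefficients.
\begin{enumerate}[label=(S\arabic*),ref=(S\arabic*)]
\item\label{S1} If $f$ is smooth, $\SSup(f^*\cF)$ consists of the pullbacks of covectors in $\SSup(\cF)$.
\item\label{S2} If $f$ is proper, every covector in $\SSup(f_*\cF)_y$ pulls back, at some point of $f^{-1}(y)$, to a covector in $\SSup(\cF)$.
\item\label{S3} $\SSup(\cF)$ is the union of the singular supports of the simple constituents of the perverse cohomology sheaves of $\cF$. It does not change when $\cF$ is tensored with a rank one local system.
\item\label{S4} Let $f$ be a function such that $df$ meets neither $\SSup(\cF)$ nor the zero section. Then $\cF$ is locally acyclic with respect to $f$, and every covector in $\SSup(\cF|_{f=0})$ is the restriction of a covector in $\SSup(\cF)$.
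\end{enumerate}

\begin{lemma}\label{lem:equivariant}
Let $a:\Gamma\times S\to S$ be an action of an algebraic group. Assume that $a^*\cF\simeq\cL\boxtimes\cF$ for a rank one local system $\cL$ on $\Gamma$. Then $\SSup(\cF)_s$ annihilates the image of $\operatorname{Lie}\Gamma$ in $T_sS$.
\end{lemma}

\begin{proof}
Both $a$ and the projection to $S$ are smooth. By \ref{S1} and \ref{S3}, the pullback under $a$ of $\xi\in\SSup(\cF)_s$ to the point $(1,s)$ is also a pullback under the projection. Hence it vanishes on $\operatorname{Lie}\Gamma$.
\end{proof}

The next lemma is a qualitative form of the bound for stalks in \cite{Saw21}.

\begin{lemma}\label{lem:stalk}
Let $P$ be a perverse sheaf on a smooth variety $S$ of pure dimension $n$. If $\dim\SSup(P)_s\leq e$, where $e\geq0$, then $\mathcal{H}^i(P)_s=0$ for $i>e-n$.
\end{lemma}

\begin{proof}
We use induction on $n$. For $n\leq e$ the claim holds because $P$ lies in degrees $\leq0$. Let $n>e$. Choose a function $f$ vanishing at $s$ with $df(s)\notin\SSup(P)_s\cup\{0\}$, and shrink $S$ so that \ref{S4} applies. Then $P|_{f=0}$ is the complex of nearby cycles of $P$, so $P|_{f=0}[-1]$ is perverse \cite[\S4]{Ill94}. The fiber at $s$ of its singular support has dimension at most $e$. By induction its stalk at $s$ lies in degrees $\leq e-n+1$, which is the claim.
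\end{proof}

\subsection{Weights.}
For a complex $\cF$ and a point $s$, put
\[
\beta_s(\cF)=\sum_P\sum_i\dim\mathcal{H}^i(P)_s .
\]
Here $P$ runs, with multiplicities, over the simple constituents over $\kk$ of all perverse cohomology sheaves of $\cF$. The function $\beta_s$ is additive on direct sums and subadditive in distinguished triangles.

\begin{proposition}\label{prop:pointwise}
Let $\cF$ be a mixed complex on a smooth variety $S$ over $\Fq$ of pure dimension $n$. Assume that
\[
\sum_{x\in S(\Fqm)}|t_{\cF,m}(x)|^2=O(q^{mw_0})\quad\text{as }m\to\infty .
\]
If $s\in S(\Fq)$ and $\dim\SSup(\cF)_s\leq e$, where $e\geq0$, then
\[
|t_{\cF,1}(s)|\leq\beta_s(\cF)\,q^{(w_0-n+e)/2}.
\]
\end{proposition}

Note that the constant implied in the hypothesis does not appear in the conclusion.

\begin{proof}
In the Grothendieck group write $[\cF]=\sum_ja_j[P_j]$, where the $P_j$ are pairwise non-isomorphic simple perverse sheaves over $\Fq$ and $a_j\neq0$. Each $P_j$ is pure of some weight $w_j$ \cite[5.3.4]{BBD82}, so $\mathcal{H}^i(P_j)$ has weights $\leq w_j+i$. By \ref{S3} and Lemma \ref{lem:stalk}, the stalk of $P_j$ at $s$ lies in degrees $\leq e-n$. Also $\sum_j|a_j|\dim\mathcal{H}^*(P_j)_s\leq\beta_s(\cF)$. It is therefore enough to prove that $w:=\max_jw_j$ is at most $w_0$.

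Suppose that $w>w_0$. Let $Z$ be the support of some $P_j$ of weight $w$, and put $d=\dim Z$. Let $J$ be the set of those $j$ for which $P_j$ has weight $w$ and support $Z$. Choose a smooth connected dense open subscheme $Z^\circ\subset Z$ over $\Fq$ with two properties. Every $P_j$ with support $Z$ restricts to a lisse sheaf on $Z^\circ$ placed in degree $-d$. Every other $P_j$ restricts to a complex in degrees $<-d$.

For $j\in J$, let $\cV_j$ be the lisse sheaf defined by $P_j$, twisted so as to have weight $0$. The $\cV_j$ are irreducible and pairwise non-isomorphic. Put $u_m=\sum_{j\in J}a_jt_{\cV_j,m}$, a function bounded independently of $m$. Uniformly on $Z^\circ(\Fqm)$ we have
\[
t_{\cF,m}=(-1)^dq^{m(w-d)/2}\,(u_m+o(1)).
\]
Since $w>w_0$, the hypothesis shows that
\[
\Sigma_m:=q^{-md}\sum_{z\in Z^\circ(\Fqm)}|u_m(z)|^2
\]
tends to zero.

On the other hand, the complex conjugate of $t_{\cV_j,m}$ is the trace function of $\cV_j^\vee$. The trace formula and \cite{Del80} give
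\[
\Sigma_m=\sum_{i,j\in J}a_ia_j\tr\bigl(F^m\mid H_c^{2d}(Z^\circ_{\kk},\cV_i\otimes\cV_j^\vee)(d)\bigr)+O(q^{-m/2}).
\]
The eigenvalues of $F$ on these spaces have absolute value $1$. For an irreducible lisse sheaf $\cV$, the space $H_c^{2d}(Z^\circ_{\kk},\cV)(d)$ is dual to $H^0(Z^\circ_{\kk},\cV^\vee)$. So the eigenvalue $1$ occurs in it once if $\cV$ is trivial, and does not occur otherwise. The sheaf $\cV_i\otimes\cV_j^\vee$ is semisimple, by Chevalley's theorem on tensor products. It contains the trivial sheaf once if $i=j$, and not at all if $i\neq j$. Hence the Ces\`aro means of the sequence $\Sigma_m$ tend to $\sum_{j\in J}a_j^2>0$, a contradiction.
\end{proof}

\subsection{Uniformity.}
We bound $\beta_s$ by quantitative sheaf theory.

\begin{proposition}[\cite{SFFK23}]\label{prop:qst}
For every $N$ there is a constant $C(N)$, independent of $p$ and $\ell$, with the following property. Let $S,S'$ be closed subvarieties of $\mathbb{A}^N$ over $\kk$, defined by equations of degree at most $N$. Let $f:S'\to S$ and $\tau:S'\to\mathbb{G}_m^n$, with $n\leq N$, be given by polynomials of degree at most $N$. Then
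\[
\beta_s(f_!\tau^*\cL)\leq C(N)
\]
for every $s\in S$ and every Kummer sheaf $\cL$ on $\mathbb{G}_m^n$.
\end{proposition}

\begin{proof}
This combines results of \cite[\S\S6, 7]{SFFK23} on the complexity of sheaves. Kummer sheaves have bounded complexity, and so do embeddings and morphisms of bounded degree. By Theorem 6.8 there, tensor products, pullbacks and direct images with compact support preserve boundedness. By Theorem 6.15, the sum of the complexities of the simple perverse constituents is then bounded. Finally, taking a stalk is a pullback to a point.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The kernel of the projector onto a series.}
Fix an $F$-stable orbit $\fo$. Let
\[
\tilde G=\{(\gamma,x)\in G\times\cB:\gamma x=x\},
\]
with projection $\rho:\tilde G\to G$. Define $\tau:\tilde G\to T$ by $\gamma\tilde x=\tilde x\,\tau(\gamma,x)$, where $\tilde x\in Y$ is any lift of $x$. Put
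\[
\cK_\cL=\rho_!\tau^*\cL,\qquad \cK_\fo=\bigoplus_{\cL\in\fo}\cK_\cL .
\]
Trivializing each $\cL$ at the identity makes $\bigoplus_{\cL\in\fo}\cL$ equivariant for $W$ and $F$. The map $\rho$ is small, and is a $W$-torsor over the regular semisimple locus. Hence $\cK_\fo[\dim G]$ is a pure perverse sheaf over $\Fq$, with an action of $W$ normalized by Frobenius.

We use the comparison of this induction with that of Deligne and Lusztig. It is due to Lusztig \cite{Lus90a} for large $q$ and to Shoji \cite{Sho95} for all $q$. With the appropriate choice between $w$ and $w^{-1}$ in the labelling, it states that
\begin{equation}\label{eq:comparison}
\tr\bigl(wF^m\mid(\cK_\fo)_\gamma\bigr)=\sum_{\theta:\ \cL_\theta\in\fo}R^\theta_{w,m}(\gamma),\qquad\gamma\in G(\Fqm).
\end{equation}
Let $V=H^*(\cB)$ be the stalk at $1$ of the complex attached to the trivial orbit. By \eqref{eq:comparison}, $\tr(wF^m\mid V)=R^1_{w,m}(1)$. Define
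\[
\cE=(\cK_\fo\otimes V)^W .
\]
This is a mixed complex over $\Fq$. By \eqref{eq:series} and \eqref{eq:comparison}, for every $m\geq1$ we have
\begin{equation}\label{eq:E}
t_{\cE,m}=\sum_{\pi\in\Irr_m(\fo)}\dim\pi\cdot\tr\pi .
\end{equation}
Compare \cite{Che22} and \cite{BITV23}, where $W$-invariants of induced sheaves are used in a similar way to produce central sheaves on $G$.

Let $\mathrm{pr}:G\times G\times H_1\times H_2\to G\times G$ be the projection, and put
\[
\mu(g,g',h_1,h_2)=h_1gh_2g'^{-1},\qquad
\cM=\mathrm{pr}_!\,\mu^*\cE,\qquad \cM_\cL=\mathrm{pr}_!\,\mu^*\cK_\cL .
\]
Over $\kk$, the complex $\cM$ is a direct summand of $\bigoplus_{\cL\in\fo}\cM_\cL\otimes V$. The theorem will follow from three facts.

\begin{proposition}\label{prop:mult}
Let $H\subset G$ be a spherical subgroup defined over $\Fq$. For fixed $G$, $H$ and $\fo$, the sum $\sum_{\pi\in\Irr_m(\fo)}\dim\pi^{H(\Fqm)}$ is bounded as $m\to\infty$.
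\end{proposition}

\begin{proposition}\label{prop:ss}
For every Kummer sheaf $\cL$, the fiber $\SSup(\cM_\cL)_{(1,1)}$ is contained in $\Lambda\times\Lambda$.
\end{proposition}

\begin{proposition}\label{prop:beta}
If $(G,H_1,H_2)$ has complexity at most $c$, then $\beta_{(1,1)}(\cM)$ is bounded in terms of $c$ alone.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $d=\dim H_1+\dim H_2$ and $\eta_m=|H_1(\Fqm)|\,|H_2(\Fqm)|$. By \eqref{eq:E} and the trace formula,
\begin{equation}\label{eq:kernel}
t_{\cM,m}(g,g')=\eta_m\sum_{\pi\in\Irr_m(\fo)}\dim\pi\cdot\tr\bigl(e_1\pi(g)e_2\pi(g')^{-1}\bigr).
\end{equation}
For each $\pi$ choose orthonormal bases $(u_a)$ of $e_1\pi$ and $(v_b)$ of $e_2\pi$, and put
\[
f_{\pi ab}(g)=\sqrt{\dim\pi}\,\langle\pi(g)v_b,u_a\rangle .
\]
The right side of \eqref{eq:kernel} equals $\eta_m\sum_{\pi,a,b}f_{\pi ab}(g)\overline{f_{\pi ab}(g')}$. By Schur orthogonality, the $f_{\pi ab}$ are orthonormal for the uniform probability measure on $G(\Fqm)$. Therefore
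\[
\sum_{g,g'}|t_{\cM,m}(g,g')|^2=\eta_m^2\,|G(\Fqm)|^2\sum_{\pi\in\Irr_m(\fo)}\dim e_1\pi\cdot\dim e_2\pi .
\]
By Proposition \ref{prop:mult}, this is $O(q^{m(2d+2\dim G)})$. By Proposition \ref{prop:ss}, $\dim\SSup(\cM)_{(1,1)}\leq2\delta$. So Proposition \ref{prop:pointwise} applies with $n=2\dim G$, $w_0=2d+2\dim G$ and $e=2\delta$, and gives
\[
|t_{\cM,1}(1,1)|\leq\beta_{(1,1)}(\cM)\,q^{d+\delta}.
\]
Since $\eta_1\geq(q-1)^d\geq(q/2)^d$, formula \eqref{eq:kernel} yields
\[
\sum_{\pi\in\Irr_1(\fo)}\dim\pi\cdot\tr(e_1e_2\mid\pi)\leq2^d\beta_{(1,1)}(\cM)\,q^\delta .
\]
We conclude by Proposition \ref{prop:beta} and the inequality $d\leq2c^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mult}.}
Results of this type are proved in \cite{AA19}, \cite{She19}. We give an argument that needs no restriction on $p$. As in \cite{Lus90b}, we cut a Deligne--Lusztig variety by the $H$-orbits.

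Replacing $H$ by its identity component only increases the sum, so we assume that $H$ is connected. Write $\phi=F^m$. Let
\[
X_w=\{gB:g^{-1}\phi(g)\in B\dot wB\},\qquad Y_w=\{gU:g^{-1}\phi(g)\in U\dot wU\}.
\]
The $T_{w,m}$-torsor $Y_w\to X_w$ and a character $\theta$ define a rank one local system $\cF_\theta$ on $X_w$, and $R^\theta_{w,m}=\sum_i(-1)^iH^i_c(X_w,\cF_\theta)$. Every $\pi\in\Irr_m(\fo)$ occurs in some $H^i_c(X_w,\cF_\theta)$ with $\cL_\theta\in\fo$, and there are at most $|W|^2$ such pairs $(w,\theta)$. So it suffices to bound the dimension of
\[
H^i_c(X_w,\cF_\theta)^{H^\phi}=H^i_c([H^\phi\backslash X_w],\cF_\theta),\qquad 0\leq i\leq2\dim\cB,
\]
independently of $m$. We use cohomology of stacks as in \cite{LO08}.

Consider the variety
\[
R=\{(h,g)\in H\times G:g^{-1}h\phi(g)\in B\dot wB\},
\]
on which $H\times B$ acts by $(a,b)\cdot(h,g)=(ah\phi(a)^{-1},agb^{-1})$. By Lang's theorem, $a\mapsto a\phi(a)^{-1}$ is an $H^\phi$-torsor over $H$. Hence
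\[
[H^\phi\backslash X_w]\simeq[R/(H\times B)].
\]
Let $\kappa:B\dot wB\to T$ send $ut\dot wu'$ to $t$, where $u,u'\in U$. If $gB\in X_w$ and $t\in T$, then $gtU\in Y_w$ if and only if
\[
\kappa(g^{-1}\phi(g))=t\cdot(\dot w\phi(t)\dot w^{-1})^{-1}.
\]
Thus the pullback of our torsor to $R$ is the pullback of a Lang isogeny of $T$ under the $H$-invariant map $(h,g)\mapsto\kappa(g^{-1}h\phi(g))$. So the pullback of $\cF_\theta$ to $R$ is the pullback of $\cL_\theta^{\pm1}$ under this map, the sign being a matter of convention.

Since $H$ is spherical, there are finitely many double cosets $Hg_0B$. Fix their representatives $g_0$ independently of $m$, and stratify $[R/(H\times B)]$ by the conditions $g\in Hg_0B$. Let $A$ be the reduced stabilizer of $g_0$ in $H\times B$, and put
\[
R_0=\{h\in H:g_0^{-1}h\phi(g_0)\in B\dot wB\}.
\]
The map from $[R_0/A]$ to the stratum of $g_0$ is a representable finite universal homeomorphism, so the two stacks have the same cohomology. The Leray spectral sequence of $[R_0/A]\to BA$ gives
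\[
\dim H_c^i([R_0/A],\cF_\theta)\leq\sum_j\dim H_c^j(R_0,\cF_\theta)\cdot\dim H_c^{i-j}(BA^\circ,\Ql).
\]
The action of $A$ on $R_0$ depends on $m$, but the right side does not involve it. The group $A$ is independent of $m$. The point $g_0$ is defined over a finite field, so $\phi(g_0)$ takes finitely many values. Hence there are only finitely many possibilities for the variety $R_0$ with its local system. The right side is therefore bounded for each $i$. Summing over the strata finishes the proof. \qed

\subsection{Proof of Proposition \ref{prop:ss}.}\label{sec:ssproof}
Let $(a,b,a',b')\in(H_1\times H_2)^2$ act by
\[
(g,g',h_1,h_2)\mapsto(agb^{-1},\ a'g'b'^{-1},\ a'h_1a^{-1},\ bh_2b'^{-1}).
\]
This conjugates $\mu$ by $a'$. Since $\cK_\cL$ is equivariant for conjugation, $\cM_\cL$ is $(H_1\times H_2)^2$-equivariant. By Lemma \ref{lem:equivariant}, both components of a covector in $\SSup(\cM_\cL)_{(1,1)}$ annihilate $\fh_1+\fh_2$. It remains to show that they lie in $\cN$.

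The map $\mathrm{pr}$ is not proper, so we first write $\cM_\cL$ as a proper direct image. By base change, $\cM_\cL$ is the direct image with compact support of the pullback of $\cL$ to
\[
Z=\{(g,g',h_1,h_2,x):h_1gh_2g'^{-1}x=x\}\subset G^2\times H_1\times H_2\times\cB.
\]
Introduce the point $y=h_1^{-1}x$. The equations of $Z$ become
\[
h_1y=x,\qquad h_2(g'^{-1}x)=g^{-1}y.
\]
Let $\cM'$ be the direct image with compact support of the same local system under the map $Z\to G^2\times\cB^2$ given by $(g,g',x,y)$. Then $\cM_\cL$ is the direct image of $\cM'$ under the proper projection to $G^2$.

For $i=1,2$ consider the variety
\[
\{(h,t,z,z')\in H_i\times T\times Y\times Y:hz=z't\}.
\]
Let $\cA_i$ be the complex on $Y\times Y$ obtained by pulling back $\cL$ along $t$ and taking the direct image with compact support along $(z,z')$. Replacing $(z,z')$ by $(zs,z's')$, for $s,s'\in T$, replaces $t$ by $tss'^{-1}$. Since $\cL$ is multiplicative, $\cA_i$ satisfies the hypothesis of Lemma \ref{lem:equivariant} for the right action of $T\times T$.

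Take a point of $Z$ and lifts $\tilde x,\tilde y\in Y$ of $x,y$. Define $t_1,t_2\in T$ by $h_1\tilde y=\tilde xt_1$ and $h_2g'^{-1}\tilde x=g^{-1}\tilde yt_2$. Then $h_1gh_2g'^{-1}\tilde x=\tilde xt_1t_2$. By base change and the K\"unneth formula, the pullback of $\cM'$ to $G^2\times Y^2$ is therefore $\alpha^*(\cA_1\boxtimes\cA_2)$, where
\[
\alpha:G^2\times Y^2\to Y^4,\qquad\alpha(g,g',\tilde x,\tilde y)=(\tilde y,\ \tilde x,\ g'^{-1}\tilde x,\ g^{-1}\tilde y).
\]
The map $\alpha$ is smooth. At the point $(1,1,\tilde x,\tilde y)$, its differential sends $\fb_y\oplus\fb_x\subset\fg\oplus\fg$ to vectors tangent to the orbit of $T\times T$ acting on the last two factors of $Y^4$.

By \ref{S1} and Lemma \ref{lem:equivariant}, every covector in $\SSup(\cM')$ at $(1,1,x,y)$ annihilates $\fb_y\oplus\fb_x$. By \ref{S2}, every covector in $\SSup(\cM_\cL)_{(1,1)}$ lies in $\fb_y^\perp\times\fb_x^\perp$ for some $x,y\in\cB$, and so lies in $\cN\times\cN$. \qed

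\subsection{Proof of Proposition \ref{prop:beta}.}
We have $|\fo|\leq|W|=\dim V$, and $|W|$ is bounded in terms of $c$. So it suffices to bound $\beta_{(1,1)}(\cM_\cL)$.

Conjugate the embedding $G\subset GL_n$ so that $B$ is upper triangular and $T$ is diagonal. The upper triangular matrices in $G$ form a solvable subgroup containing $B$, which must be $B$. The unitriangular ones form $U$. Thus $B$, $U$, their conjugates, and the groups $U_w=U\cap\dot wU^-\dot w^{-1}$ are defined by equations of bounded degree. Here $U^-$ is the opposite unipotent subgroup. Since $T$ is a subtorus of $\mathbb{G}_m^n$, the sheaf $\cL$ is the restriction of a Kummer sheaf on $\mathbb{G}_m^n$.

Stratify the variety $Z$ of Subsection \ref{sec:ssproof} according to the Bruhat cell containing $x$. The stratum of $w$ is
\[
\{(g,g',h_1,h_2,u,b)\in G^2\times H_1\times H_2\times U_w\times B:\ h_1gh_2g'^{-1}u\dot w=u\dot wb\}.
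\]
On it, $\cL$ is pulled back along the diagonal entries of $b$. View $GL_n$ as a closed subvariety of $\mathbb{A}^{n^2+1}$. Then Proposition \ref{prop:qst} applies to the projection of each stratum to $G^2$, with $N$ depending only on $c$. The complex $\cM_\cL$ is a successive extension of the $|W|$ resulting direct images, and $\beta_{(1,1)}$ is subadditive. \qed

\section{Symmetric spaces}\label{sec:symmetric}

\subsection{Spherical functions.}
From now on $q$ is odd. Let $\sigma$ be an involution of $G$ defined over $\Fq$, and let $K=G^\sigma$. The \emph{type} of $(G,\sigma)$ is the based root datum of $G$, together with the automorphism of it induced by $\sigma$. The constants implied in the symbols $\ll$, $\gg$, $\asymp$ depend only on the type.

A torus is \emph{$\sigma$-split} if $\sigma$ acts on it by inversion. The maximal $\sigma$-split tori over $\kk$ have a common dimension $r$, the rank of the symmetric space. For $g\in G$ put $x_g=g\sigma(g)^{-1}$ and
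\[
\delta(g)=\dim\{\xi\in\cN:\ \sigma\xi=-\xi,\ \Ad^*(x_g)\xi=\xi\}.
\]
We call $g$ \emph{regular} if $x_g$ lies in a maximal $\sigma$-split torus $A$ with $Z_G(x_g)^\circ=Z_G(A)$.

Let $e$ be the projector onto the $K(\Fq)$-fixed vectors in a representation $\pi$. The operator-valued function $g\mapsto e\pi(g)e$ is the spherical function of $\pi$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm.

\begin{theorem}\label{thm:symmetric}
Let $g\in G(\Fq)$, and let $\pi$ be an irreducible representation of $G(\Fq)$.
\begin{enumerate}[label=\alph*),ref=\alph*)]
\item We have $\|e\pi(g)e\|^2\ll q^{\delta(g)}/\dim\pi$.
\item If $g$ is regular, then $\delta(g)=0$, and so $\|e\pi(g)e\|\ll(\dim\pi)^{-1/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) We apply Theorem \ref{thm:main} to $H_1=K$ and $H_2=gKg^{-1}$. These groups are spherical by \cite{Spr85}, and $\tr(e_1e_2\mid\pi)=\|e\pi(g)e\|^2$. They are the fixed subgroups of the involutions $\sigma$ and $\operatorname{Int}(x_g)\circ\sigma$. As $p$ is odd, $\fh_1^\perp$ and $\fh_2^\perp$ are the $(-1)$-eigenspaces of these involutions on $\fg^*$. Hence $\delta=\delta(g)$.

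It remains to bound the complexity. Over $\kk$ we have $\sigma=\operatorname{Int}(a)\circ\sigma_0$, where $\sigma_0$ is a pinned automorphism. The split model of $G$ over $\mathbb{Z}$ and its automorphism $\sigma_0$ depend only on the type. Fix a closed embedding of $G\rtimes\langle\sigma_0\rangle$ in some $GL_n$ over $\mathbb{Z}$. Then $K$ is the centralizer in $G$ of the matrix $a\sigma_0$, so it is cut out in $G$ by linear equations.

b) Choose a maximal torus $T'\supset A$. Let $\xi\in\cN$ satisfy $\sigma\xi=-\xi$ and $\Ad^*(x_g)\xi=\xi$. The second condition shows that $\xi$ vanishes on the root spaces of $T'$ on which $x_g$ acts nontrivially. The other root subgroups lie in the derived group of $Z_G(A)$, on which $\sigma$ acts trivially, see \cite{Ric82}. By the first condition, $\xi$ vanishes on their Lie algebras too. In particular, $\xi$ is fixed by $T'$.

The set $\{x\in\cB:\xi\in\fb_x^\perp\}$ is therefore nonempty, closed and $T'$-stable. It contains a $T'$-fixed point, so $\xi$ vanishes on $\operatorname{Lie}T'$. Hence $\xi=0$.
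\end{proof}

\subsection{Eigenvalues of invariant graphs.}
Put $X=G(\Fq)/K(\Fq)$. The graph attached to $g$ has an edge from the coset of $h$ to the coset of $h'$ when $h^{-1}h'\in K(\Fq)gK(\Fq)$. Let $n_g$ be its valency. On $\mathbb{C}[X]=\bigoplus_\pi\pi^*\otimes e\pi$, the adjacency operator acts by $n_g\cdot e\pi(g)e$ on the second factors. The eigenvalues coming from the summand of $\pi$ are said to belong to $\pi$.

\begin{corollary}\label{cor:graphs}
Let $g\in G(\Fq)$ be regular.
\begin{enumerate}[label=\alph*),ref=\alph*)]
\item Every eigenvalue $\lambda$ belonging to $\pi$ satisfies $|\lambda|\ll n_g/\sqrt{\dim\pi}$.
\item Counted with multiplicity, all but $\ll|X|/q$ of the $|X|$ eigenvalues satisfy $|\lambda|\ll\sqrt{n_g}$.
\item There are $\ll q^r$ irreducible representations $\pi$ with $e\pi\neq0$, and $\gg q^r$ of them satisfy $\|e\pi(g)e\|\gg(\dim\pi)^{-1/2}$.
\end{enumerate}
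\end{corollary}

\begin{proof}
Part a) is immediate from Theorem \ref{thm:symmetric}.

Put $d=\dim G/K-r$. By \cite{Ric82}, the categorical quotient of $G/K$ by $K$ has dimension $r$, each of its fibers consists of finitely many $K$-orbits, and the orbit of the regular point $gK$ has dimension $d$. Thus $|X|\asymp q^{d+r}$ and $n_g\asymp q^d$. It also follows that the variety
\[
\{(k,h)\in K\times G:h^{-1}kh\in K\}
\]
has dimension at most $2\dim K+r$. It is defined by equations of bounded degree, so it has $\ll q^{2\dim K+r}$ rational points. By Burnside's lemma,
\begin{equation}\label{eq:cosets}
\sum_\pi(\dim e\pi)^2=|K(\Fq)\backslash X|\ll q^r .
\end{equation}

For b), recall that each $\dim\pi$ is the value at $q$ of a polynomial from a finite list depending only on the type \cite{Lus84}, \cite[Chapter 2]{GM20}. So either $\dim\pi\gg q^d$ or $\dim\pi\ll q^{d-1}$. In the first case a) gives $|\lambda|\ll\sqrt{n_g}$. By \eqref{eq:cosets}, the representations of the second kind account for $\ll q^{d+r-1}$ eigenvalues.

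For c), the first assertion follows from \eqref{eq:cosets}. The Plancherel formula gives
\[
\sum_\pi\dim\pi\cdot\|e\pi(g)e\|^2=|X|/n_g\asymp q^r .
\]
This sum has $\ll q^r$ nonzero terms, and each is $\ll1$ by Theorem \ref{thm:symmetric}. Hence $\gg q^r$ of the terms are $\gg1$.
\end{proof}

\begin{remark}
Take $G=GL_n$, $n\geq2$, and $K=O_n$. Then $X$ is a congruence class of invertible symmetric matrices. An element $g$ is regular when $gg^{t}$ has $n$ distinct eigenvalues. Every irreducible representation of $GL_n(\Fq)$ of dimension greater than one has dimension $\gg q^{n-1}$. So all eigenvalues not belonging to one-dimensional representations satisfy $|\lambda|\ll n_g\,q^{-(n-1)/2}$. The Plancherel formula alone gives no spectral gap in this example.
\end{remark}

\begin{thebibliography}{SFFK23}

\bibitem[AA19]{AA19} A.~Aizenbud and N.~Avni. Bounds on multiplicities of spherical spaces over finite fields. \emph{J. Pure Appl. Algebra}, 223, 2019.

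\bibitem[Bar23]{Bar23} O.~Barrett. The singular support of an $\ell$-adic sheaf. arXiv preprint, 2023.

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

\bibitem[Bei16]{Bei16} A.~Beilinson. Constructible sheaves are holonomic. \emph{Selecta Math.}, 22, 2016.

\bibitem[BITV23]{BITV23} R.~Bezrukavnikov, A.~Ionov, K.~Tolmachov, and Y.~Varshavsky. Equivariant derived category of a reductive group as a categorical center. arXiv preprint, 2023.

\bibitem[BKS90]{BKS90} E.~Bannai, N.~Kawanaka, and S.-Y.~Song. The character table of the Hecke algebra $\mathcal{H}(GL_{2n}(\Fq),Sp_{2n}(\Fq))$. \emph{J. Algebra}, 129, 1990.

\bibitem[BST04]{BST04} E.~Bannai, O.~Shimabukuro, and H.~Tanaka. Finite analogues of non-Euclidean spaces and Ramanujan graphs. \emph{European J. Combin.}, 25, 2004.

\bibitem[Che22]{Che22} T.-H.~Chen. On a conjecture of Braverman--Kazhdan. \emph{J. Amer. Math. Soc.}, 35, 2022.

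\bibitem[Del80]{Del80} P.~Deligne. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES}, 52, 1980.

\bibitem[DL76]{DL76} P.~Deligne and G.~Lusztig. Representations of reductive groups over finite fields. \emph{Ann. of Math.}, 103, 1976.

\bibitem[DM91]{DM91} F.~Digne and J.~Michel. \emph{Representations of Finite Groups of Lie Type}. Cambridge University Press, 1991.

\bibitem[GHS08]{GHS08} S.~Gurevich, R.~Hadani, and N.~Sochen. The finite harmonic oscillator and its applications to sequences, communication, and radar. \emph{IEEE Trans. Inform. Theory}, 54, 2008.

\bibitem[Gin89]{Gin89} V.~Ginzburg. Admissible modules on a symmetric space. \emph{Ast\'erisque}, 173--174, 1989.

\bibitem[GM20]{GM20} M.~Geck and G.~Malle. \emph{The Character Theory of Finite Groups of Lie Type: A Guided Tour}. Cambridge University Press, 2020.

\bibitem[Gro92]{Gro92} I.~Grojnowski. \emph{Character Sheaves on Symmetric Spaces}. PhD thesis, MIT, 1992.

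\bibitem[Hen01]{Hen01} A.~Henderson. Spherical functions of the symmetric space $G(\mathbb{F}_{q^2})/G(\Fq)$. \emph{Represent. Theory}, 5, 2001.

\bibitem[Ill94]{Ill94} L.~Illusie. Autour du th\'eor\`eme de monodromie locale. \emph{Ast\'erisque}, 223, 1994.

\bibitem[Kat93]{Kat93} N.~M.~Katz. Estimates for Soto-Andrade sums. \emph{J. Reine Angew. Math.}, 438, 1993.

\bibitem[Kat05]{Kat05} N.~M.~Katz. \emph{Moments, Monodromy, and Perversity: A Diophantine Perspective}. Princeton University Press, 2005.

\bibitem[LO08]{LO08} Y.~Laszlo and M.~Olsson. The six operations for sheaves on Artin stacks II: Adic coefficients. \emph{Publ. Math. IH\'ES}, 107, 2008.

\bibitem[Lus84]{Lus84} G.~Lusztig. \emph{Characters of Reductive Groups over a Finite Field}. Princeton University Press, 1984.

\bibitem[Lus90a]{Lus90a} G.~Lusztig. Green functions and character sheaves. \emph{Ann. of Math.}, 131, 1990.

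\bibitem[Lus90b]{Lus90b} G.~Lusztig. Symmetric spaces over a finite field. In \emph{The Grothendieck Festschrift, Vol.~III}. Birkh\"auser, 1990.

\bibitem[MV88]{MV88} I.~Mirkovi\'c and K.~Vilonen. Characteristic varieties of character sheaves. \emph{Invent. Math.}, 93, 1988.

\bibitem[Ric82]{Ric82} R.~W.~Richardson. Orbits, invariants, and representations associated to involutions of reductive groups. \emph{Invent. Math.}, 66, 1982.

\bibitem[Saw21]{Saw21} W.~Sawin. A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\Fq(T))$ with squarefree level. \emph{Proc. Lond. Math. Soc.}, 123, 2021.

\bibitem[SFFK23]{SFFK23} W.~Sawin, A.~Forey, J.~Fres\'an, and E.~Kowalski. Quantitative sheaf theory. \emph{J. Amer. Math. Soc.}, 36, 2023.

\bibitem[She19]{She19} S.~Shechter. Bounds on multiplicities of spherical spaces over finite fields -- the general case. arXiv preprint, 2019.

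\bibitem[Sho95]{Sho95} T.~Shoji. Character sheaves and almost characters of reductive groups, II. \emph{Adv. Math.}, 111, 1995.

\bibitem[Spr85]{Spr85} T.~A.~Springer. Some results on algebraic groups with involutions. In \emph{Algebraic Groups and Related Topics}, Adv. Stud. Pure Math. 6, 1985.

\bibitem[Ter99]{Ter99} A.~Terras. \emph{Fourier Analysis on Finite Groups and Applications}. Cambridge University Press, 1999.

\end{thebibliography}
\end{document}
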